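\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bff}{\mathbf{f}}
\DeclareMathOperator{\dist}{dist}

\title[$L^q$ dimensions with arbitrary rotations]{The $L^q$ dimensions of self-similar measures in $\R^d$ with arbitrary rotations}
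\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $L^q$ dimensions, for all $q>1$, of every self-similar measure on $\R^d$ whose maps have algebraic coefficients. The contraction ratios may differ, the rotations need not commute, and no separation or irreducibility is assumed. The formula shows that any loss of dimension comes from exact coincidences modulo a subspace preserved by a subsystem. For arbitrary real coefficients, we prove a version with super-exponentially close coincidences. The proofs combine P.~Shmerkin's inverse theorem with an entropy formulation of $L^q$ norms and a recurrence argument for subspaces.
\end{abstract}

\maketitle

\section{Introduction and main results}

We begin with notation. Let $\Phi=\{f_i(x)=r_iO_ix+t_i\}_{i\in\Lambda}$ be a finite family of similarities of $\R^d$, with $r_i\in(0,1)$ and $O_i\in O(d)$. Let $(p_i)$ be a positive probability vector, and let $\mu=\sum_ip_if_i\mu$ be the associated self-similar measure. Fix a closed ball $\bB$, centered at $0$ and of integer radius, that every $f_i$ maps into its interior.

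All logarithms have base $2$. For a word $w=i_1\dots i_n$ we put $f_w=f_{i_1}\circ\dots\circ f_{i_n}$, define $r_w,O_w,p_w$ as the corresponding products, and write $\ell(w)=\log(1/r_w)$. For real $s$, let $\Lambda_s$ be the set of words with $\ell(w)\ge s$ that have no proper prefix with this property. For a set $\Omega$ of words, $p(\Omega)=\sum_{w\in\Omega}p_w$.

Let $\cD_s$ be the partition into dyadic cubes of side $2^{-\lfloor s\rfloor}$. For $q>1$, the $L^q$ spectrum and the $L^q$ dimension of $\mu$ are
\[
\tau(q)=\lim_{s\to\infty}-\frac1s\log\sum_{Q\in\cD_s}\mu(Q)^q,\qquad \dim_q\mu=\frac{\tau(q)}{q-1}.
\]
The limit exists by \cite{PS}. The classical prediction is $\tau(q)=\min\{d(q-1),T(q)\}$, where $T(q)$ solves $\sum_ip_i^qr_i^{-T(q)}=1$.

We write $\G(d,k)$ for the set of $k$-dimensional linear subspaces, and $P_V$ for the orthogonal projection with \emph{kernel} $V$. The distance between subspaces is $\dist(V,V')=\|P_V-P_{V'}\|$.

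\begin{definition}\label{def:dioph}
The system $\Phi$ is \textbf{Diophantine} if, for every $J$ and every integer polynomial $P$ in the coefficients of $J$ affine maps, there is $C$ such that $P(f_{w_1},\dots,f_{w_J})$ is either $0$ or at least $2^{-Cn}$ in absolute value, for all $n\ge1$ and all words $w_j$ of length at most $n$.
\end{definition}

Every system with algebraic coefficients is Diophantine. So is the system with given algebraic linear parts, for almost every choice of translations; see \S\ref{ss:hyp}. Exact overlaps are allowed.

For a linear subspace $V\le\R^d$, define
\begin{equation}\label{eq:TV}
T_V(q)=\liminf_{s\to\infty}-\frac1s\log\ \sup_{x\in\bB}\ \sum_{y\in V^\perp}p\big\{w\in\Lambda_s: O_wV=V,\ P_Vf_w(x)=y\big\}^q .
\end{equation}
This exponent counts exact coincidences modulo $V$ among the words that preserve $V$. It is $+\infty$ if there are no such words. Here is our main result.

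\begin{theorem}\label{thm:main}
Let $\Phi$ be a Diophantine system on $\R^d$, for example any system with algebraic coefficients. Then, for every positive probability vector and every $q>1$,
\[
\tau(q)=\min_{V\le\R^d}\big\{(q-1)\dim V+T_V(q)\big\}.
\]
\end{theorem}

\begin{remark}
The choice $V=\R^d$ gives $d(q-1)$, and $V=0$ gives at most $T(q)$. The classical prediction can thus fail in three ways: through exact overlaps, through many distinct maps agreeing at one point, or through a subsystem that overfills the translates of a subspace it preserves. The theorem says that these mechanisms, possibly combined, account for the whole loss. The last two occur in irreducible systems without exact overlaps (see \S\ref{ss:plane} and \S\ref{ss:free}), where they have no effect on the Hausdorff dimension.
\end{remark}

\begin{remark}
On the line, Shmerkin \cite{Sh19} proved the classical prediction under exponential separation. Using the inverse theorem of \cite{Sh23}, Corso and Shmerkin \cite{CS} extended this to \emph{homogeneous} systems on $\R^d$, in which all maps have the same linear part. They assume exponential separation and a condition on the measure called $q$-unsaturation on lines. Theorem \ref{thm:main} allows arbitrary linear parts, and it also gives the answer when unsaturation fails. Usuki \cite{Us} discovered the effect of common fixed points on $L^q$ spectra, for M\"obius systems in dimension one. See also \cite{SU} for non-homogeneous slicing problems.

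The counterpart for Hausdorff dimension is Hochman's theorem \cite{Ho}. For that dimension, separation hypotheses were recently removed on the line \cite{OA,KK}, and an extension to virtually solvable rotation groups is reported in \cite{KK}. These results do not determine $\tau(q)$ for $q>1$, and we do not use them.
\end{remark}

In many cases the supremum over $x$ can be eliminated. Let $\widetilde T_V(q)$ be defined as in \eqref{eq:TV}, but grouping the words with $O_wV=V$ according to the \emph{map} they induce on $\R^d/V$. Let
\[
\alpha=\inf_{x\in\R^d}\ \liminf_{s\to\infty}-\frac1s\log p\{w\in\Lambda_s:f_w(x)=x\}.
\]
We say that $\Phi$ has \textbf{small stabilizers} if, uniformly over subspaces $V,V'$ other than $0$ and $\R^d$, there are only $2^{o(n)}$ distinct matrices $O_w$ with $|w|\le n$ and $O_wV'=V$. This holds when the $O_i$ generate a virtually abelian group, and for all algebraic systems with $d\le3$.

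\begin{theorem}\label{thm:small}
If $\Phi$ is Diophantine and has small stabilizers, then for every $q>1$,
\[
\tau(q)=\min\Big\{q\alpha,\ \inf_{V\le\R^d}\big((q-1)\dim V+\widetilde T_V(q)\big)\Big\}.
\]
\end{theorem}

On the way to these theorems we prove the following one, which requires no hypothesis.

\begin{theorem}\label{thm:approx}
Let $\mu$ be any self-similar measure on $\R^d$, and let $q>1$, $K\ge1$. Put
\[
\Sigma_{n,j}=\sup\sum_{Q\in\cD_{Kn}}p\big\{w\in\Lambda_n:\dist(O_wV',V)\le2^{-Kn},\ P_Vf_w(x)\in Q\big\}^q,
\]
where the supremum is over $V,V'\in\G(d,j)$ and $x\in\bB$. Then
\[
\tau(q)=\min_{0\le j\le d}\Big\{(q-1)j+\liminf_{n\to\infty}-\frac1n\log\Sigma_{n,j}\Big\}.
\]
\end{theorem}

\begin{remark}
We do not know whether Theorem \ref{thm:main} holds without the Diophantine condition. For general real coefficients we obtain only Theorem \ref{thm:approx}.
\end{remark}

The proof runs as follows. We express $L^q$ norms as the minimal cost of a random word, and we minimize over all projections of a given rank as well. At a suitable rank, unsaturation is then automatic, and the inverse theorem leads to Theorem \ref{thm:approx}. Next we show that every nearly optimal subspace is very close to one determined by short words. This forces the subspaces seen along an optimal word to keep returning to a finite set, and two returns produce a subsystem.

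\section{Entropy and separation lemmas}

Fix $q>1$ and write $\tau=\tau(q)$. Constants may depend on $\Phi,p,q,\bB$. All random variables take finitely many values. We write $H$ for entropy, $I$ for mutual information, and $H_s(Y)$ for the entropy of the cube of $\cD_s$ containing $Y$. We use freely that $H_s(Y)$ changes by $O(1)$ if we perturb $Y$ by $O(2^{-s})$, change $s$ by $O(1)$, or apply an isometry. The same is true of the logarithm of a sum of $q$-th powers of masses of cubes.

Put $x_w=f_w(0)\in\bB$ and $V_w=O_w^{-1}V$, so that
\begin{equation}\label{eq:cocycle}
P_Vx_{uv}=P_Vx_u+r_uO_uP_{V_u}x_v .
\end{equation}
Words with $\ell(w)=O(N)$ have only $N^{O(1)}$ different ratios.

We start with a form of the Gibbs variational principle.

\begin{lemma}\label{lem:gibbs}
Let $\lambda$ be a positive measure on a finite set $\Omega$, and let $\phi$ be a map on $\Omega$. For every random element $A$ of $\Omega$,
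\[
q\big(\E\log(1/\lambda(A))-H(A)\big)+(q-1)H(\phi(A))\ge-\log\sum_y\lambda(\phi^{-1}y)^q,
\]
and equality holds for some $A$.
\end{lemma}
\begin{proof}
Let $m_y=\mathbb P(\phi(A)=y)$ and $\lambda_y=\lambda(\phi^{-1}y)$. By the log-sum inequality, the left side is at least $\sum m_y\log(m_y/\lambda_y^q)\ge-\log\sum\lambda_y^q$. Equality holds when $\mathbb P(A=a)$ is proportional to $\lambda(a)\lambda_{\phi(a)}^{q-1}$.
\end{proof}

For a random word $A$ and a random variable $\xi$, let
\[
D(A)=\E\log(1/p_A)-H(A),\qquad D(A|\xi)=D(A)+I(A;\xi).
\]
A random word of \emph{level} $N$ is a random element $A$ of $\Lambda_N$. Its \emph{cost} along $V$ is
\[
\cC_V(A)=qD(A)+(q-1)H_N(P_Vx_A).
\]
Let $\sigma_N(V)$ be the least possible cost at level $N$. By Lemma \ref{lem:gibbs} and self-similarity,
\begin{equation}\label{eq:sigma}
\sigma_N(V)=-\log\sum_{Q\in\cD_N}p\{w\in\Lambda_N:P_Vx_w\in Q\}^q=-\log\sum_{Q\in\cD_N}P_V\mu(Q)^q+O(1).
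\end{equation}
For $s\le N$, let $A_s$ be the prefix of $A$ in $\Lambda_s$. For a possible prefix $u$, let $A^u$ be the remainder of $A$, conditioned on $A$ starting with $u$. It has level $N-\ell(u)$.

\begin{lemma}\label{lem:chain}
For $0\le s\le N$, with the expectation taken over $u=A_s$,
\[
\cC_V(A)\ge\cC_V(A_s)+\E\,\cC_{V_u}(A^u)-O(1).
\]
\end{lemma}
\begin{proof}
The chain rule gives $D(A)=D(A_s)+\E D(A^u)$. The word $A_s$ determines $P_Vx_A$ up to $O(2^{-s})$, so $H_N(P_Vx_A)\ge H_s(P_Vx_{A_s})+H_N(P_Vx_A|A_s)-O(1)$. Now use \eqref{eq:cocycle}.
\end{proof}

Hence $\inf_{V\in\G(d,j)}\sigma_s(V)$ is superadditive in $s$ up to a constant, and the limit
\[
\tau_j=\lim_{s\to\infty}\frac1s\inf_{V\in\G(d,j)}\sigma_s(V)
\]
exists. There is a nondecreasing function $\psi(s)=o(s)$ such that
\begin{equation}\label{eq:lower}
\sigma_s(V)\ge\tau_{\dim V}\,s-\psi(s)\qquad\text{for all }V\text{ and }s\ge0.
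\end{equation}
For $V\subset U$ and $A$ of level $N$, counting cubes gives
\begin{equation}\label{eq:mono}
\cC_V(A)+(q-1)N\dim V\le\cC_U(A)+(q-1)N\dim U+O(1).
\end{equation}
So $\tau_j+(q-1)j$ is nondecreasing in $j$, and it starts at $\tau_0=\tau$.

Since $|f_w(x)-x_w|=O(r_w)$ for $x\in\bB$, the sum in \eqref{eq:TV} is $O(2^{-\sigma_s(V)})$, and the sum in Theorem \ref{thm:approx} is $O(2^{-\sigma_n(V)})$. Also $\widetilde T_V\ge T_V$ and $q\alpha\ge T_0$. \emph{This proves the inequality $\le$ in all three theorems.}

From now on, let $k$ be the largest integer with $\tau_k+(q-1)k=\tau$, and put $\beta=\tau_k$. If $k=d$, then $\tau=d(q-1)$, and $V=\R^d$ gives equality in all three theorems. So we assume that $k<d$. There is then $\gamma>0$ such that
\begin{equation}\label{eq:gap}
\tau_{k+j}+(q-1)j\ge\beta+\gamma\qquad(1\le j\le d-k).
\end{equation}

\begin{definition}
Consider pairs $(A,V)$, indexed by a sequence of real numbers $N\to\infty$, where $A$ has level $N$ and $V\in\G(d,k)$. We call $(A,V)$ \textbf{extremal} if $\cC_V(A)\le\beta N+o(N)$.
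\end{definition}

Extremal pairs exist along every sequence, by the definition of $\beta$.

\begin{lemma}\label{lem:extremal}
Let $(A,V)$ be extremal, let $0\le n=n(N)\le N$, and write $A=A_nB$.
\begin{enumerate}[\rm(i)]
\item $\cC_V(A_n)=\beta n+o(N)$ and $\E\,\cC_{V_u}(A^u)=\beta(N-n)+o(N)$, where $u=A_n$.
\item Suppose that $I(A;\xi)=o(N)$. Any set of values of $\xi$ whose probability is bounded below contains a value such that $(A,V)$ remains extremal after conditioning on it.
\item $I(A_n;B)=o(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from Lemma \ref{lem:chain} and \eqref{eq:lower}. In (ii), the conditional costs have mean at most $\cC_V(A)+qI(A;\xi)$, and each is at least $\beta N-\psi(N)$.

For (iii), note that $\cC_0(A)\le\tau N+o(N)$ by \eqref{eq:mono}. Lemma \ref{lem:chain} and \eqref{eq:lower} give
\[
qD(B|A_n)+(q-1)H_{N-n}(x_B|A_n)\le\tau(N-n)+o(N).
\]
The ratio $\rho=r_{A_n}$ determines the level of $B$, so \eqref{eq:lower} also gives
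\[
qD(B|\rho)+(q-1)H_{N-n}(x_B|\rho)\ge\tau(N-n)-o(N).
\]
When we condition on $A_n$ in place of $\rho$, the term $D$ increases by $I(A_n;B|\rho)$, and the entropy decreases by at most this amount. As $q-(q-1)=1$, we get $I(A_n;B|\rho)=o(N)$. Finally, $H(\rho)=O(\log N)$.
\end{proof}

The Diophantine condition enters only through the next lemma. Semialgebraic sets and functions are understood to be defined over $\mathbb Q$, and we use the Tarski--Seidenberg theorem without comment. A tuple $\bff=(f_{w_1},\dots,f_{w_J})$ has \emph{complexity at most} $n\ge1$ if $\ell(w_j)\le2n$ for all $j$.

\begin{lemma}\label{lem:liouville}
Let $\Phi$ be Diophantine.
\begin{enumerate}[\rm(i)]
\item For each semialgebraic function $F$ there is $C$ such that $F(\bff)=0$ or $|F(\bff)|\ge2^{-Cn}$, for all $\bff$ of complexity at most $n$ in its domain.
\item Let $\mathcal Z$ be a compact semialgebraic set, and let $F(\bff,z)\ge0$ be semialgebraic and continuous in $z\in\mathcal Z$. There is $C$ such that, if $\bff$ has complexity at most $n$ and $F(\bff,z)\le2^{-Cn}$, then $F(\bff,\cdot)$ has a zero in $\mathcal Z$ within $2^{-n}$ of $z$.
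\end{enumerate}
\end{lemma}
\begin{proof}
(i) The graph of $F$ is described by the signs of finitely many integer polynomials $P(\bff,y)$. For given $\bff$, one of them vanishes at $y=F(\bff)$ without vanishing identically in $y$, since otherwise the fiber of the graph would contain an interval. Its nonzero coefficients lie between $2^{-O(n)}$ and $O(1)$ in absolute value. So its nonzero roots have absolute value at least $2^{-O(n)}$.

(ii) Choose $u\in\Lambda_n$. Take the minimum of $F(\bff,\cdot)$ over the points at distance at least $r_u$ from all of its zeros, or take $1$ if there are no such points. This is a positive semialgebraic function of $(\bff,f_u)$, and (i) applies.
\end{proof}

\section{Proofs of the theorems}

\subsection{Shmerkin's inverse theorem and flattening}

We use the following part of \cite[Theorem 1.2]{Sh23}. Here $\|\nu\|_q^q=\sum_x\nu(x)^q$.

\begin{theorem}[Shmerkin]\label{thm:inverse}
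Given $d'\ge1$, $q>1$ and $\delta>0$, for every large integer $L$ there is $\e_0>0$ with the following property. Let $S$ be large, let $m=SL$, and let $\mu',\nu'$ be probability measures on $2^{-m}\Z^{d'}\cap[0,1)^{d'}$ with $\|\mu'*\nu'\|_q\ge2^{-\e_0m}\|\mu'\|_q$. Then there are subsets $E,F$ of their respective supports, and integers $R_s\ge1$ and $0\le k_s\le d'$ for $0\le s<S$, such that:
\begin{enumerate}[\rm(a)]
\item $\|\mu'|_E\|_q\ge2^{-\delta m}\|\mu'\|_q$, the values of $\mu'$ on $E$ differ by a factor of at most $2$, and $\nu'(F)\ge2^{-\delta m}$.
\item If $Q\in\cD_{sL}$ meets $E$, then $E\cap Q$ meets exactly $R_s$ cubes of $\cD_{(s+1)L}$. Its projection onto some subspace of codimension $k_s$ meets at most $2^{-(k_s-\delta)L}R_s$ of them.
\item If $k_s=0$ and $Q\in\cD_{sL}$, then $F\cap Q$ lies in one cube of $\cD_{(s+1)L}$.
\end{enumerate}
\end{theorem}

The next proposition is the analogue of the smoothing theorems of \cite{Sh19,CS}. The gap \eqref{eq:gap} plays the role of the unsaturation hypothesis of \cite{CS}.

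\begin{prop}\label{prop:flat}
Given $\eta,C_0>0$, there is $\e>0$ such that the following hold uniformly over $V\in\G(d,k)$, for all large $M$.
\begin{enumerate}[\rm(i)]
\item If $\nu$ is a probability measure on $V^\perp\cap B(0,C_0)$ with $\nu(Q)\le2^{-\eta M}$ for all $Q\in\cD_M$, then
\[
\sum_{Q\in\cD_M}(\nu*P_V\mu)(Q)^q\le2^{-(\beta+\e)M}.
\]
\item If $A$ has level $M$ and $Z$ is a random point of $V^\perp\cap B(0,C_0)$, not necessarily independent of $A$, then
\[
qD(A|Z)+(q-1)H_M(Z+P_Vx_A)\ge\beta M+\e\big(H_M(Z)-\eta M\big)-o(M).
\]
\end{enumerate}
\end{prop}
\begin{proof}
(i) Choose $\delta$ small, then $L$ large, then $\e<\min(\delta,\e_0)$. Suppose that the claim fails for a large $M$, and take $m=SL$ within $L$ of $M$. Identify $V^\perp$ with $\R^{d-k}$ by a similarity of ratio $\asymp1$, so that after translation the support of $\nu$ and all the points $P_Vx_w$ lie in the unit cube.

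Let $y(w)$ be $P_Vx_w$ rounded down to $2^{-m}\Z^{d-k}$. Let $\mu'$ be the image under $y$ of the weights $p$ on $\Lambda_m$, and let $\nu'$ be the corresponding rounding of $\nu$. By \eqref{eq:lower} and Young's inequality,
\[
2^{-\beta m+o(m)}\ge\|\mu'\|_q^q\ge\|\mu'*\nu'\|_q^q\ge2^{-(\beta+\e)m-o(m)}.
\]
So Theorem \ref{thm:inverse} applies. Let $\mathcal J=\{s:k_s\ge1\}$. By (a) and (c), we have $2^{\eta m/2}\le|F|\le2^{dL|\mathcal J|}$. Hence $|\mathcal J|\ge\eta S/(2d)$.

Define a random word $A\in\Lambda_m$ by choosing $y(A)$ uniformly in $E$, and then choosing $A$ in that fiber of $y$ with probability proportional to $p$. By (a),
\begin{equation}\label{eq:flat-upper}
qD(A)+(q-1)\log|E|\le-\log\|\mu'|_E\|_q^q+q\le(\beta+\e+q\delta)m+o(m).
\end{equation}

Fix $s$. Write $A_{(s+1)L}=A_{sL}A'$, and let $Q\in\cD_{sL}$ be the cube containing $y(A)$. Since $H(Q|A_{sL})=O(1)$,
\[
D(A'|A_{sL},Q)\le D(A_{(s+1)L})-D(A_{sL})+O(1).
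\]
Given $Q$, property (b) provides a subspace $U\supset V$ of dimension $k+k_s$ such that $P_Ux_A$ lies in $O(2^{-(k_s-\delta)L}R_s)$ cubes of $\cD_{(s+1)L}$. Condition on $Q$ and on $A_{sL}=u$, and apply \eqref{eq:lower} to $A'$ and $U_u$. Averaging, and using \eqref{eq:cocycle} and \eqref{eq:gap}, we get
\[
q\big(D(A_{(s+1)L})-D(A_{sL})\big)+(q-1)\log R_s\ge(\beta+\gamma\mathbf 1_{\mathcal J}(s)-q\delta)L-\psi(L)-O(1).
\]
Sum over $s$. As $|E|=\prod_sR_s$, comparison with \eqref{eq:flat-upper} gives
\[
\frac{\gamma\eta}{2d}\le\e+2q\delta+\frac{\psi(L)+O(1)}{L}+o(1).
\]
This is false if $\delta$ is small and $L$ is large.

(ii) Let $\mathcal L$ be the event that $Z$ lies in a cube of $\cD_M$ of probability at most $2^{-\eta M/2}$, and put $\lambda=\mathbb P(\mathcal L)$. Then
\[
H_M(Z)\le\eta M/2+\lambda dM+O(1).
\]
Conditioning on $Z$ shows that the left side of (ii) is always at least $\beta M-o(M)$. This settles the case $\lambda\le\eta/(4d)$.

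Otherwise the law $\nu$ of $Z$ given $\mathcal L$ satisfies the hypothesis of (i) with $\eta/3$. Let $\e'$ be the resulting constant. By Lemma \ref{lem:gibbs} with the measure $\nu\times p$, the left side of (ii), computed conditionally on $\mathcal L$, is at least $(\beta+\e')M-O(1)$. By concavity of entropy, the unconditioned left side is at least $\beta M+\lambda\e'M-o(M)$. This gives (ii) with $\e=\e'/d$. Decreasing $\e$ preserves both claims.
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}

We first show that, once the tail of an extremal word is fixed, its prefix creates almost no entropy at finer scales. To obtain convolutions we freeze the rotation of the prefix, as in Hochman's linearization \cite{Ho}.

\begin{prop}\label{prop:fine}
Let $(A,V)$ be extremal, let $0\le n\le N$, and write $A=A_nB$. There is a value $b$ of $B$ such that, if $\Omega$ is the set of values of $A_n$ given $B=b$, then
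\[
\sum_{Q\in\cD_N}p\{w\in\Omega:P_Vf_w(x_b)\in Q\}^q\ge2^{-\beta n-o(N)}.
\]
\end{prop}
\begin{proof}
Put $Y=P_Vx_A$ and $M=\lfloor\sqrt N\rfloor$. Let $\widetilde O$ be a nearest point to $O_{A_n}$ in a $2^{-M}$-net of $O(d)$ of size $2^{O(M)}$. Then $\zeta=(r_{A_n},\widetilde O)$ has entropy $O(M)$.

Let $s$ run over the numbers $n,n+M,n+2M,\dots$ with $s+M\le N$. Write $A_s=A_nB_s$ and $A_{s+M}=A_sA'$, and put $Y^s=P_Vx_{A_s}$. Let $\xi_s$ consist of $\zeta$, $B_s$, and the cube of $\cD_s$ containing $Y^s$. Thus $\xi_s$ is a function of $A_s$. We have
\begin{equation}\label{eq:linearize}
Y=Y^s+r_{A_s}P_V\widetilde OO_{B_s}x_{A'}+O(2^{-s-M}).
\end{equation}
Given $\xi_s$, the similarity $r_{A_s}\widetilde OO_{B_s}$ is fixed, $A'$ has a fixed level $M-O(1)$, and $Y^s$ lies in a fixed cube of $\cD_s$. Undo this similarity and apply Proposition \ref{prop:flat}(ii), with the subspace $(\widetilde OO_{B_s})^{-1}V$ and with $Z$ the centered and rescaled $Y^s$. Averaging over $\xi_s$, we obtain for any $\eta>0$
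\[
qD(A'|\xi_s,Y^s)+(q-1)H_{s+M}(Y|\xi_s)\ge\beta M+\e\big(H_{s+M}(Y^s|\xi_s)-\eta M\big)-o(M).
\]
The left side is at most
\[
q\big(D(A_{s+M})-D(A_s)\big)+(q-1)\big(H_{s+M}(Y)-H_s(Y)\big)+O(1).
\]
These bounds add up to at most $\cC_V(A)-\cC_V(A_n)+o(N)=\beta(N-n)+o(N)$. Since $\eta$ is arbitrary,
\[
\sum_sH_{s+M}(Y^s|\xi_s)=o(N).
\]

By \eqref{eq:linearize}, the pair $(\zeta,B)$ determines $Y-Y^s$ up to $O(2^{-s-M})$. It also determines $B_s$. Therefore
\[
H_{s+M}(Y|\zeta,B)-H_s(Y|\zeta,B)\le H_{s+M}(Y^s|\xi_s)+O(1).
\]
Summing gives $H_N(Y|B)\le H_n(Y)+o(N)$. By Lemma \ref{lem:extremal}(i) and (iii),
\[
qD(A_n|B)+(q-1)H_N\big(P_Vf_{A_n}(x_B)\,\big|\,B\big)\le\beta n+o(N).
\]
Choose a value $b$ at which the conditional quantity is at most this mean, and apply Lemma \ref{lem:gibbs} on $\Omega$.
\end{proof}

Next we show that the subspace $V_{A_n}$ is essentially not random. The reason is that a tail saturated along two different subspaces would be saturated along their sum. Put $\kappa=\min\{1/4,\gamma/(4q)\}$.

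\begin{prop}\label{prop:direction}
Let $(A,V)$ be extremal and let $n\le\kappa N$. There are an extremal pair $(\widehat A,V)$, with every value of $\widehat A$ a value of $A$, and a subspace $V'\in\G(d,k)$, such that $r_{\widehat A_n}$ is constant and $\dist(V_{\widehat A_n},V')\le2^{-\kappa N}$ almost surely.
\end{prop}
\begin{proof}
By Lemma \ref{lem:extremal}(ii) we may assume that $r_{A_n}$ is constant. Write $A=wB$ with $w=A_n$, so that $B$ has a fixed level $N'\ge N/2$. Let $w'$ be a conditionally independent copy of $w$ given $B$. By Lemma \ref{lem:extremal}(iii),
\begin{equation}\label{eq:copy}
I(B;w'|w)\le I(B;w')=I(A;w')=o(N).
\end{equation}
Let $\widetilde B$ be $B$ conditioned on the value of $(w,w')$. For a subspace $U$, put
\[
\cE(U)=\cC_U(\widetilde B)+(q-1)N'\dim U-\tau N'.
\]
By \eqref{eq:lower} and \eqref{eq:gap}, we always have $\cE(U)\ge-\psi(N)$, and $\cE(U)\ge\gamma N'-\psi(N)$ when $\dim U>k$. By Lemma \ref{lem:extremal}(i), \eqref{eq:copy} and symmetry, $\cE(V_w)$ and $\cE(V_{w'})$ have mean $o(N)$. So they are $o(N)$ in probability.

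Suppose that $\dist(V_w,V_{w'})>2^{-\kappa N}$. Then some line $e\subset V_{w'}$ makes an angle of at least $2^{-\kappa N}$ with $V_w$. Consider the cubes of $\cD_{N'}$ containing $P_{V_w}x$ and $P_ex$. Each of them determines the cube of $P_{V_w+e}\,x$ up to $O(1)$ choices. Together they determine the cube of $x$ up to $O(2^{\kappa N})$ choices. By submodularity of entropy,
\[
\cE(V_w+e)+\cE(0)\le\cE(V_w)+\cE(e)+(q-1)\kappa N+O(1).
\]
Also $\cE(e)\le\cE(V_{w'})+O(1)$ by \eqref{eq:mono}. It follows that $\cE(V_w)+\cE(V_{w'})\ge\gamma N/4-o(N)$.

Hence $\dist(V_w,V_{w'})\le2^{-\kappa N}$ with probability $1-o(1)$. By \eqref{eq:copy} and Lemma \ref{lem:extremal}(ii), we can condition on this event and on a value of $w'$ while keeping the pair extremal. Take $V'=V_{w'}$.
\end{proof}

To prove Theorem \ref{thm:approx}, take an extremal pair of level $N=Kn/\kappa$. Apply Proposition \ref{prop:direction}, and then Proposition \ref{prop:fine} to the new pair. Merging cubes can only increase a sum of $q$-th powers, so $\Sigma_{n,k}\ge2^{-\beta n-o(n)}$. Since $\beta+(q-1)k=\tau$, this is the remaining inequality. \qed

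\subsection{Proof of Theorem \ref{thm:main}}

From now on $\Phi$ is Diophantine. We first make the coincidences exact.

\begin{lemma}\label{lem:exact}
There is $C_1\ge4$ with the following property. Fix $K\ge1$, and let $(A,V)$ be extremal of level $N=C_1Kn$. For large $n$, there are a word $b$, disjoint sets $\Omega_j\subset\Lambda_n$, a point $x_*\in\bB$ and $V_*\in\G(d,k)$ such that:
\begin{enumerate}[\rm(a)]
\item All $w\in\bigcup_j\Omega_j$ have the same ratio, and $wb$ is a value of $A$.
\item $\sum_jp(\Omega_j)^q\ge2^{-\beta n-o(n)}$.
\item The plane $f_w(x_*+V_*)$ is the same for all $w\in\Omega_j$.
\item $|x_*-x_b|\le2^{-2Kn}$, and $\dist(O_wV_*,V)\le2^{-Kn}$ for $w\in\bigcup_j\Omega_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $C_1\ge2/\kappa$ and apply Propositions \ref{prop:direction} and \ref{prop:fine}. Divide $\Omega$ into classes $\Omega_j$ according to the cube of $\cD_N$ containing $P_Vf_w(x_b)$. This gives (a) and (b).

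For $w,w'$ in one class, $g=f_w^{-1}f_{w'}$ is an isometry. Writing $O_g$ for its linear part, we have
\begin{equation}\label{eq:almost}
|P_{V'}(g(x_b)-x_b)|+\dist(O_gV',V')=O(2^{n-\kappa N}).
\end{equation}
View these isometries as $(d+1)\times(d+1)$ matrices, and choose $J=(d+1)^2$ of them, with repetitions allowed, that span the rest. An affine plane preserved by these $J$ isometries is preserved by all of them.

Apply Lemma \ref{lem:liouville}(ii) on $\bB\times\G(d,k)$, with $2Kn$ in place of $n$, to the sum of the $J$ expressions \eqref{eq:almost}. If $C_1$ is large enough, we obtain an invariant plane $x_*+V_*$ with $x_*$ and $V_*$ within $2^{-2Kn}$ of $x_b$ and $V'$. This gives (c) and (d).
\end{proof}

Let $G$ be a family of isometries, and let $W_1,W_2$ be $G$-invariant affine planes with directions $V_1,V_2$. The points of $W_1$ closest to $W_2$ form an invariant plane with direction $V_1\cap V_2$. Consequently all invariant planes of least dimension have the same direction, which we call $\mathsf V(G)$, and every invariant plane contains one of them.

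Call a subspace \emph{$n$-special} if it equals $O_v^{-1}O_u\mathsf V(G)$, where $G$ consists of $J$ isometries of the form $f_w^{-1}f_{w'}$, and all the words involved have $\ell\le2n$. Let $\cS_n$ be the set of $n$-special subspaces of dimension $k$. These sets are finite and increase with $n$. By Lemma \ref{lem:liouville}(i), there is $C_2$ such that
\begin{equation}\label{eq:separated}
\text{distinct elements of $\cS_n$ are at distance at least $2^{-C_2n}$.}
\end{equation}

\begin{lemma}\label{lem:rigid}
For each $K\ge1$ there are $\e>0$ and $n_0$ such that, for $n\ge n_0$, $N=C_1Kn$ and $V\in\G(d,k)$,
\[
\sigma_N(V)\le(\beta+\e)N\quad\Longrightarrow\quad\dist(V,\cS_n)\le2^{-Kn}.
\]
\end{lemma}
\begin{proof}
Otherwise there is an extremal pair $(A,V)$ with $\dist(V,\cS_n)>2^{-Kn}$ along a sequence. Apply Lemma \ref{lem:exact}, and let $G$ be the family of $J$ isometries from its proof. If $V_*=\mathsf V(G)$, then $O_wV_*\in\cS_n$, which contradicts (d). So $W=x_*+V_*$ contains an invariant plane $W'$ of smaller dimension.

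For $w\in\Omega_j$, the planes $f_wW$ and $f_wW'$ depend only on $j$. The point $f_w(x_*)$ lies in $f_wW$, at distance $r_w\dist(x_*,W')$ from $f_wW'$, and this distance does not depend on $w$. So these points lie on a product of a plane and a sphere, possibly of radius zero, of total dimension at most $k-1$. The part of such a set in $\bB$ meets $O(2^{(k-1)n})$ cubes of $\cD_n$, whatever the radius. H\"older's inequality in each class gives
\[
2^{-\sigma_n(0)}\gtrsim2^{-(q-1)(k-1)n}\sum_jp(\Omega_j)^q\ge2^{-\tau n+(q-1)n-o(n)}.
\]
This contradicts \eqref{eq:lower}.
\end{proof}

We now find words that preserve a subspace exactly. Step 1 below is the familiar comparison of successive approximations from Gelfond's transcendence criterion.

\begin{lemma}\label{lem:return}
For each $\theta>0$ there are a fixed special subspace $U\in\G(d,k)$, an extremal pair $(A,U)$ of level $N$, and numbers $n\asymp N$ with $n\le\theta N$, such that $O_{A_n}U=U$ almost surely.
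\end{lemma}
\begin{proof}
\emph{Step 1: a finite set of subspaces.} Apply Lemma \ref{lem:rigid} with $K=2C_2+2$. We may take $n_0$ as large as we wish. Put $n_j=2^jn_0$ and $\cS=\cS_{n_0}$. For $V\in\G(d,k)$, let $t(V)$ be the least number $t=C_1Kn_j$ with $\sigma_t(V)>(\beta+\e)t$, or $\infty$ if there is none.

Suppose that $t(V)>C_1Kn_j$. For each $i\le j$ there is $U_i\in\cS_{n_i}$ within $2^{-Kn_i}$ of $V$. For $i<j$, we have $\dist(U_i,U_{i+1})<2^{-C_2n_{i+1}}$, so $U_i=U_{i+1}$ by \eqref{eq:separated}. Thus $\dist(V,\cS)\le2^{-Kn_j}$. With $c=1/(4C_1)$, it follows that for large $N$,
\begin{equation}\label{eq:return}
t(V)>N/2\quad\Longrightarrow\quad\dist(V,\cS)\le2^{-cN}.
\end{equation}

\emph{Step 2: returns are frequent.} Let $(A,V)$ be extremal of level $N$. Call a prefix $u$ of $A$ a \emph{return} if $t(V_u)>N/2$. Fix $0<a<a'\le1/4$. We claim that, with probability $1-o(1)$, there is a return with $aN\le\ell(u)\le a'N$.

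Start with $u_0=A_{aN}$. Stop at $u_i$ if it is a return or if $\ell(u_i)>a'N$. Otherwise let $u_{i+1}$ be the prefix of $A$ at level $\ell(u_i)+t(V_{u_i})$, which is at most $3N/4$. At such a step, $\ell(u_{i+1})-\ell(u_i)=t(V_{u_i})+O(1)$. So if $n_0$ is large, Lemma \ref{lem:chain} gives
\[
\cC_{V_{u_i}}(A^{u_i})\ge\E\Big[(\beta+\tfrac\e2)\big(\ell(u_{i+1})-\ell(u_i)\big)+\cC_{V_{u_{i+1}}}(A^{u_{i+1}})\ \Big|\ u_i\Big].
\]
Iterate this up to the final prefix $u_*$, and use \eqref{eq:lower} before $u_0$ and after $u_*$. We get
\[
\cC_V(A)\ge\beta N+\tfrac\e2\,\E\big[\ell(u_*)-\ell(u_0)\big]-o(N).
\]
By extremality the expectation is $o(N)$, and the claim follows.

\emph{Step 3: closing a loop.} Apply Step 2 to the intervals $[2iaN,(2i+1)aN]$ for $1\le i\le|\cS|+1$, where $a>0$ is small. By \eqref{eq:return} and the pigeonhole principle, with probability $1-o(1)$ there are prefixes $u,uv$ and $U\in\cS$ such that $V_u$ and $V_{uv}$ are both within $2^{-cN}$ of $U$, and
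\[
aN\le\ell(v)\le(2|\cS|+3)aN .
\]
Then $\dist(U_v,U)\le2^{1-cN}$, and both subspaces belong to $\cS_{\ell(v)}$. If $a$ is small enough, \eqref{eq:separated} forces $O_vU=U$, and also $\ell(v)\le\theta cN$. We may assume that $\theta<1$.

The triple $(\ell(u),\ell(v),U)$ takes $N^{O(1)}$ values. By Lemma \ref{lem:extremal}(ii), we may assume that the event above holds almost surely and that the triple is a constant $(s,n,U)$. Then $u=A_s$ and $uv=A_{s+n}$.

By Lemma \ref{lem:extremal}(i), the pair $(A^u,V_u)$ is extremal for some value $u$, and so is $((A^u)_{cN},V_u)$. Replacing $V_u$ by $U$ changes the cost of the latter by $O(1)$. The prefix of $(A^u)_{cN}$ at level $n$ is $v$. Finally, pass to a subsequence along which $U\in\cS$ is constant.
\end{proof}

To finish, apply Proposition \ref{prop:fine} to the pair given by Lemma \ref{lem:return}. We obtain $x\in\bB$ and disjoint classes $\Omega_j\subset\Lambda_n$ of words preserving $U$, with $\sum_jp(\Omega_j)^q\ge2^{-\beta n-o(n)}$, such that
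\[
|P_U(f_w-f_{w'})(x)|=O(2^{-n/\theta})\qquad(w,w'\in\Omega_j).
\]
Choose $J$ of the affine maps $f_w-f_{w'}$ that span all the others. The subspace $U$ is a semialgebraic function of a tuple of bounded complexity. So if $\theta$ was chosen small enough in terms of $\Phi$ and $\bB$, Lemma \ref{lem:liouville}(ii) gives $x_*\in\bB$ at which all these expressions vanish. Thus $P_Uf_w(x_*)$ is constant on each class. Hence $T_U(q)\le\beta$, that is, $(q-1)\dim U+T_U(q)\le\tau$. \qed

\subsection{Proof of Theorem \ref{thm:small}}

Let $U$ be the subspace just found. Suppose that $k>0$. The words in $\Lambda_s$ that preserve $U$ have $2^{o(s)}$ linear parts, and the induced map is determined by the linear part and by $P_Uf_w(x)$. H\"older's inequality gives $\widetilde T_U=T_U$, and we are done. We are also done if $\widetilde T_0(q)=\tau$.

So assume that $k=0$ and $\widetilde T_0(q)>\tau=\beta$. We show that $q\alpha\le\tau$ by running the recurrence argument with points in place of subspaces.

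Call a point $n$-special if it equals $f_v^{-1}f_u(z)$, where $u,v,G$ are as in the definition of $n$-special subspaces and $z$ is the \emph{unique} common fixed point of $G$. There are $2^{O(n)}$ such points. They satisfy \eqref{eq:separated}, after increasing $C_2$, by Lemma \ref{lem:liouville}(i).

Let $(A,0)$ be extremal of level $N=C_1Kn$. We claim that
\begin{equation}\label{eq:near-point}
\text{with probability $1-o(1)$, $x_A$ is within $2^{-2Kn}$ of an $n$-special point.}
\end{equation}
If not, Lemma \ref{lem:extremal}(ii) gives an extremal pair, along a subsequence, for which this never happens. Apply Lemma \ref{lem:exact} to it. If $x_*$ is the only common fixed point of $G$, then $x_{wb}$ is within $2^{-2Kn}$ of the special point $f_w(x_*)$, a contradiction. Otherwise the linear parts of $G$ fix a vector $e\ne0$. Then $r_w$, $O_we$ and $f_w(x_*)$ are constant on each class. As stabilizers are small, each class contains only $2^{o(n)}$ distinct maps. By (b) and H\"older's inequality we get $\widetilde T_0(q)\le\tau$, again a contradiction. This proves \eqref{eq:near-point}.

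Say that $A$ is \emph{$y$-admissible} if $y\in f_A(\bB)$ almost surely. In that case $A_s$ is $y$-admissible, $A^u$ is $y_u$-admissible for $y_u=f_u^{-1}(y)$, and $\cC_0(A)=qD(A)+O(1)$. Let $\sigma_N(y)\in[0,\infty]$ be the least cost $\cC_0(A)$ of a $y$-admissible word of level $N$. For such a word, $|y-x_A|=O(2^{-N})$. So \eqref{eq:near-point} shows that Lemma \ref{lem:rigid} holds with $y$ in place of $V$ and special points in place of $\cS_n$.

Admissible extremal words exist. Indeed, for any extremal $(A,0)$, \eqref{eq:near-point} gives $H_{N/C_1}(x_A)\le O(N/K)+o(N)$ for every $K$, so this entropy is $o(N)$. By Lemma \ref{lem:extremal}(ii), we may assume that $x_A$ lies in a single cube of $\cD_{N/C_1}$. All points $x_w$ lie in a fixed compact subset of the interior of $\bB$. So for a large constant $C$, the extremal word $A_{N/C_1-C}$ is $y$-admissible for any $y$ in that cube.

Steps 1 and 2 of Lemma \ref{lem:return} used only Lemmas \ref{lem:chain} and \ref{lem:rigid} and the bounds \eqref{eq:lower} and \eqref{eq:separated}. They therefore apply with $y_u$ in place of $V_u$. In Step 3, the points $y_u$ and $y_{uv}$ are within $2^{-cN}$ of a point $z$ from a fixed finite set. Thus $|f_v^{-1}(z)-z|\le2^{1+\ell(v)-cN}$, and for small $a$ this again forces $f_v(z)=z$.

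Conditioning as in that step, we get a random word $v$ of level $n\asymp N$ that fixes $z$ and has $qD(v)\le\tau n+o(n)$. Lemma \ref{lem:gibbs} with constant $\phi$ yields
\[
p\{w\in\Lambda_n:f_w(z)=z\}^q\ge2^{-\tau n-o(n)}.
\]
Some $z$ occurs infinitely often, so $q\alpha\le\tau$. \qed

\section{Connections and applications}

\subsection{Checking the hypotheses}\label{ss:hyp}

Suppose that the coefficients of $\Phi$ lie in a number field. The value of $P$ in Definition \ref{def:dioph} then has a denominator of size $2^{O(n)}$, and all its conjugates are $2^{O(n)}$. Taking the norm shows that $\Phi$ is Diophantine.

Now let only the linear parts be algebraic, and let the translations $t$ range over a linear space with an algebraic basis. The value of $P$ is a polynomial in $t$ of bounded degree, whose nonzero coefficients are at least $2^{-O(n)}$. Unless it vanishes identically, the part of a fixed ball on which it is smaller than $2^{-Cn}$ has measure at most $2^{O(n)-cCn}$, where $c>0$ depends only on the degree. There are $2^{O(n)}$ tuples of words and countably many $P$. By the Borel--Cantelli lemma, $\Phi$ is Diophantine for almost every $t$.

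Finitely generated virtually abelian groups have polynomial growth, so they give small stabilizers. This covers $d\le2$.

Let $d=3$, and let the $O_i$ have entries in a number field $F$. The rotations about a line have index $4$ in its stabilizer in $O(3)$. So it is enough to count the rotations about a given line that are products of at most $2n$ matrices $O_i^{\pm1}$. If one of them has order greater than $2$, then its eigenvalues are distinct, and the others are polynomials in it over $F$. Their eigenvalues therefore lie in a single extension of $F$ of degree at most $2$. These eigenvalues have logarithmic height $O(n)$, and they are units outside a fixed finite set of rational primes. The logarithmic embedding sends them into a ball of radius $O(n)$ in a space of bounded dimension. By Northcott's theorem, its kernel is uniformly bounded and its image is uniformly separated. The count is thus $n^{O(1)}$, and $\Phi$ has small stabilizers.

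\subsection{Planar self-similar measures}\label{ss:plane}

Recall that $\Phi$ has no exact overlaps if distinct words give distinct maps. In that case $\widetilde T_0(q)=T(q)$, because $\sum_{w\in\Lambda_s}p_w^qr_w^{-T(q)}=1$.

\begin{corollary}
Let $\Phi$ be Diophantine, and suppose that the $O_i$ generate a virtually abelian group, as they always do when $d=2$. Then
\[
\tau(q)=\min_V\big\{(q-1)\dim V+\widetilde T_V(q)\big\}\qquad(q>1).
\]
In particular, let $f_i(z)=\lambda_iz+t_i$ be a system on $\mathbb C$ with algebraic coefficients and no exact overlaps. If no nonempty product of the $\lambda_i$ is real, then $\tau(q)=\min\{2(q-1),T(q)\}$ for all $q>1$.
\end{corollary}
\begin{proof}
The words in $\Lambda_s$ have $s^{O(1)}$ linear parts, so $T_V=\widetilde T_V$ for every $V$, and Theorem \ref{thm:main} applies. In the second claim, no nonempty word preserves a line.
\end{proof}

It is not enough to assume that one of the rotations is irrational. Take
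\[
f_0(z)=\tfrac{3+4i}{20}z+t_0,\qquad f_j(z)=\tfrac14z+t_j\quad(1\le j\le8),
\]
with real $t_j$ and weights $p_0=\e$, $p_j=(1-\e)/8$. If two words of equal length start with different letters $j,j'$, then $t_j$ has a coefficient of modulus at least $1/3$ in the difference of their translations. So for almost every $t$, the system is Diophantine and has no exact overlaps. For fixed $q$, we have $T(q)/(q-1)\to3/2$ as $\e\to0$. But $T_\R(q)\le-\frac q2\log(1-\e)$, and hence $\dim_q\mu\le1+o(1)$.

\subsection{Free groups of rotations}\label{ss:free}

For freely generating rotations of $\R^3$, common fixed points are the only obstruction.

\begin{corollary}
Let $\Phi$ be a Diophantine system on $\R^3$ whose rotations form a basis of a free subgroup of $SO(3)$. Then
\[
\tau(q)=\min\{3(q-1),\ T(q),\ q\alpha\}\qquad(q>1).
\]
If any two words with a common fixed point are powers of a single word, the last term can be omitted.
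\end{corollary}
\begin{proof}
There are no exact overlaps. In the free group, the stabilizer of a line or a plane is virtually abelian, hence cyclic. So any coset of it contains $O(n)$ words of length at most $n$. Thus stabilizers are small, and $\widetilde T_V(q)\ge T(q)$ whenever $\dim V\in\{1,2\}$. Now apply Theorem \ref{thm:small}. Under the last hypothesis, at most one word of $\Lambda_s$ fixes a given point. Since $p_w^q\le r_w^{T(q)}$, we get $q\alpha\ge T(q)$.
\end{proof}

The term $q\alpha$ cannot be omitted in general. If several maps of ratio $r$ and total weight $1-\e$ fix the origin, then $\alpha\le\log(1-\e)/\log r$, which tends to $0$ with $\e$. When these maps have equal weights, $T(q)$ stays bounded away from $0$. This is the Euclidean counterpart of the linear regime found by Usuki \cite{Us}.

\subsection{Frostman exponents}

The Frostman exponent $\dim_\infty\mu$ is the supremum of the numbers $a$ such that $\mu(B(x,r))=O(r^a)$ uniformly in $x$. It equals $\lim_{q\to\infty}\dim_q\mu$. Put
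\[
T_V^\infty=\liminf_{s\to\infty}-\frac1s\log\sup_{x\in\bB,\ y\in V^\perp}p\{w\in\Lambda_s:O_wV=V,\ P_Vf_w(x)=y\}.
\]

\begin{corollary}
For every Diophantine system on $\R^d$,
\[
\dim_\infty\mu=\inf_{V\le\R^d}\big(\dim V+T_V^\infty\big).
\]
\end{corollary}
\begin{proof}
If $a_y\ge0$ and $\sum a_y\le1$, then $(\max a_y)^q\le\sum a_y^q\le(\max a_y)^{q-1}$. Hence $(q-1)T_V^\infty\le T_V(q)\le qT_V^\infty$. By Theorem \ref{thm:main}, $\dim_q\mu$ lies between the stated infimum and $q/(q-1)$ times it. Let $q\to\infty$.
\end{proof}

\end{document}
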